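# Homological mirror symmetry for all symmetric powers of punctured spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lekili and Polishchuk conjectured that the ℤ-graded wrapped Fukaya category of the $n$-th symmetric power of a sphere with $n+k+1$ punctures is the derived category of an explicit union of toric varieties. They proved this for $n\le 2$ and for $k=1$. We prove it for all $n$ and $k$, together with its partially wrapped and multigraded forms. The proof uses Koszul duality to realize Ozsváth and Szabó's bordered algebras on the mirror side.

## 1. Introduction

Fix a field $\Bbbk$ and integers $n,k\ge1$, and put $m=n+k$. Let $\Sigma$ be a sphere with punctures $x_1,\dots,x_{n+1},v_1,\dots,v_k$. Then $\mathcal V=\operatorname{Sym}^n\Sigma$ is the complement of $m+1$ generic hyperplanes in $\mathbb{CP}^n$. Let $\eta_0$ be the grading structure in which chords around the $x_i$ have degree $0$ and chords around the $v_j$ have degree $2$. Let $\Lambda$ be the stop defined by one point on the boundary circle at $x_{n+1}$.

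Lekili and Polishchuk [LP2] constructed a small toric resolution $\mathcal Y_{n,k}$ of
$$X_1\cdots X_{n+1}=V_1\cdots V_k,$$
and a partial compactification $\overline{\mathcal Y}_{n,k}$; see §3. Let $\mathcal Z_{n,k}$ and $\overline{\mathcal Z}_{n,k}$ be the loci $V_1=\dots=V_k=0$. The torus $\mathbb T$ has character lattice $H=H_1(\Sigma)=H_1(\mathcal V)$. Write $\mathcal W^H$ for the $H$-graded wrapped category, recalled in §7.

**Theorem A.** *For all $n,k\ge 1$ there are quasi-equivalences of ℤ-graded categories*
$$\mathcal W(\mathcal V,\eta_0)\simeq D^b(\mathcal Z_{n,k}),\qquad \mathcal W(\mathcal V,\Lambda,\eta_0)\simeq D^b(\overline{\mathcal Z}_{n,k}).$$
*They lift to quasi-equivalences*
$$\mathcal W^H(\mathcal V)\simeq D^b_{\mathbb T}(\mathcal Z_{n,k}),\qquad \mathcal W^H(\mathcal V,\Lambda)\simeq D^b_{\mathbb T}(\overline{\mathcal Z}_{n,k}).$$

By [Is], the equivariant categories on the right are categories of equivariant matrix factorizations of $\sum U_jV_j$. So these are the four equivalences for $\mathcal V$ predicted in Conjectures 1.2.1 and 1.4.1 of [LP2].

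The main new ingredient is algebraic. Let $B\supset C$ be the Ozsváth–Szabó bordered algebras defined in §2. Here $C$ is the algebra $\mathcal C(m,n)$ of [OS2], with coefficients in $\Bbbk$. Write gr for finitely generated $H$-graded right modules.

**Theorem B.** *The category $D^b(\overline{\mathcal Z}_{n,k})$ has an explicit generator whose derived endomorphism algebra is formal, with cohomology $B$. Moreover*
$$D^b_{\mathbb T}(\overline{\mathcal Z}_{n,k})\simeq D^b(\operatorname{gr}B),\qquad D^b_{\mathbb T}(\mathcal Z_{n,k})\simeq D^b(\operatorname{gr}C).$$

Conjecture 1.2.1 of [LP2] has one further assertion, about a *relative* wrapped category over $\mathbb A^k$. We do not construct that category or prove that assertion. Section 8 proves an algebraic counterpart.

### Previous results

- Mirror symmetry for punctured spheres is due to Abouzaid, Auroux, Efimov, Katzarkov and Orlov [AAEKO].
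- The first equivalence of Theorem A was proved for $k=1$ in [LP1]. For $n\le2$, [LP2] proves all the equivalences except the multigraded fully wrapped one.
- Morimura, Sibilla and Zhou [MSZ] prove 2-periodic mirror symmetry for complete intersections in algebraic tori. The manifold $\mathcal V$ is such a complete intersection, so we claim no novelty for the 2-periodic, fully wrapped statement. That statement does not supply the ℤ-graded, multigraded or partially wrapped equivalences.
- Gammage and Shende [GS] treat very affine hypersurfaces, and Koževnikov [Ko] treats very affine Batyrev–Borisov complete intersections.
- Lee, Li, Liu and Mak [LLLM] compute partially wrapped categories of arrangement complements in terms of algebras, rather than mirror varieties.

To our knowledge, Theorem A was open whenever $n\ge3$ and $k\ge2$.

### Method

In *The pong algebra* [OS2], a bordered algebra in variables $U_i$ is studied through Koszul dual complexes over a second set of variables. These complexes reduce to tensor products of two-term complexes whose differentials are products of variables along intervals. A weight grading then pins down the higher products.

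Our geometric construction has a similar shape. The dual variables are the functions $V_j$. The interval products cut out runs of components of their divisors. Morphisms are computed on the smooth total space, and Koszul duality converts the $V_j$ into the $U_j$.

The strategy of adding a stop, proving formality and then localizing is due to Lekili and Polishchuk. The auxiliary objects $\nabla_T$ below play the role of the standard modules of [LLM]. We use them as in the theory of tilting objects in highest weight categories.

Throughout, categories are idempotent complete, and "generate" allows direct summands. In graded or equivariant categories it also allows twists by $H$.

## 2. The bordered algebras

Identify $H$ with the Laurent monomials in $X_1,\dots,X_n,V_1,\dots,V_k$. A *degree* is an element of $\mathbb Z\times H$, consisting of a cohomological degree and a weight. Put
$$\deg X_i=(0,X_i),\qquad \deg V_j=(0,V_j),\qquad \deg U_j=(2,V_j^{-1}),$$
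$$R=\Bbbk[z_1,\dots,z_m],\qquad (z_1,\dots,z_m)=(X_n,\dots,X_1,U_1,\dots,U_k).$$
Let $\delta$ be the cohomological degree plus twice the total $V$-exponent of the weight. Then $R$ lies in $\delta$-degree $0$, and differentials have $\delta$-degree $1$.

A *state* is a set $S=\{s_1<\dots<s_n\}\subset[0,m]$. Two states $S,S'$ are *close* if $|s_a-s'_a|\le1$ for all $a$.

For close states, call $t\in[0,m+1]$ *crossed* if $t=\max(s_a,s'_a)$ for some $a$ with $s_a\neq s'_a$. If $s_a=s'_a$, then $s_a$ and $s_a+1$ are uncrossed, and we join them. This divides the uncrossed integers into intervals, called *blocks*. Put
$$\gamma_{SS'}=\prod_{a:\,s'_a<s_a}z_{s_a},\qquad A(S,S')=\gamma_{SS'}\cdot R\Big/\Big(\prod_{t\in G}z_t:\ G\subset[1,m]\text{ a block}\Big).$$
Put $A(S,S')=0$ if the states are not close.

Regard $A(S,S')$ as the morphisms from $S$ to $S'$, and compose by multiplying monomials. The resulting algebra $A$ is the algebra $\mathcal B(m,n)$ of Ozsváth and Szabó [OS1, Prop. 3.7], with coefficients in $\Bbbk$. Write $e_S$ for its idempotents, and put
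$$e_l=\sum_{m\notin S}e_S,\qquad e_r=\sum_{0\notin S}e_S,\qquad e=e_le_r,\qquad B=e_lAe_l,\qquad C=eAe.$$
Call $S$ a *left state* if $m\notin S$, and *bounded* if $0,m\notin S$.

If $S'$ is obtained from $S$ by replacing $t-1$ with $t$, we call $\gamma_{SS'}=1$ a *right move* and $\gamma_{S'S}=z_t$ a *left move* across $t$. Every $\gamma_{SS'}$ is a product of moves, one for each $a$ with $s_a\ne s'_a$. Indeed, make the left moves in increasing order of $a$, and then the right moves in decreasing order.

A *vertex* of $S$ is a set $T=\{t_1<\dots<t_n\}\subset[1,m]$ with $t_a\in\{s_a,s_a+1\}$ for all $a$. Put
$$z^{S,T}=\prod_{a:\,t_a=s_a}z_{t_a},\qquad \Bbbk[z_T]=R/(z_t:t\notin T).$$
Let $\mathcal S_T$ be the set of left states having $T$ as a vertex. In the coordinatewise order its least element is $T-1=\{t_a-1\}$.

**Lemma 1.** *Let $S,S'$ be left states.*

1. *As a graded vector space, $B(S,S')=\bigoplus_T z^{S,T}\Bbbk[z_T]$, summed over the common vertices of $S$ and $S'$.*
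2. *Reduction of monomials to $\Bbbk[z_T]$ gives an injective algebra map*
$$B\hookrightarrow\prod_T\operatorname{Mat}_{\mathcal S_T}\big(\Bbbk[z_T^{\pm1}]\big).$$

*Proof.* States that are not close have no common vertex. For close states, a common vertex is obtained from $[0,m]$ by deleting one element of each block in $[0,m]$, with $0$ deleted from its block.

Given a basis monomial, delete from each other block the first element whose variable does not divide it. The monomials that give $T$ are exactly those of $z^{S,T}\Bbbk[z_T]$. This proves (1) and injectivity.

For multiplicativity, suppose $S'$ is close to $S$ and to $S''$, and $T$ is a vertex of $S$ and $S''$ but not of $S'$. We must show that $\gamma_{SS'}\gamma_{S'S''}$ vanishes in $\Bbbk[z_T]$. If $s'_a>t_a$ for some $a$, take $a$ maximal. Then $z_{t_a+1}$ divides $\gamma_{S'S''}$, and $t_a+1\notin T$ by maximality. Otherwise take $a$ minimal with $s'_a<t_a-1$. Then $z_{t_a-1}$ divides $\gamma_{SS'}$, and $t_a-1\notin T$. ∎

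The states are the $0$-cells of a cube complex
$$\{y\in[0,m]^n\subset\mathbb R^n:\ \lceil y_a\rceil<\lfloor y_{a+1}\rfloor\text{ for all }a<n\},$$
whose edges are the moves. It is contractible: slide $y_1$ to its least value, then $y_2$, and so on. The same argument contracts the subcomplexes spanned by the left states and by each $\mathcal S_T$.

## 3. The toric variety

Let $\mathbf e_1,\dots,\mathbf e_n,\mathbf f_1,\dots,\mathbf f_k$ be the basis dual to the $X_i,V_j$, and put $\mathbf e_{n+1}=\mathbf f_{k+1}=0$. Give
$$\Pi=\big([1,n+1]\times[1,k+1]\big)\setminus\{(n+1,k+1)\}$$
the product order.

Let $Y=Y_{n,k}$ be the toric variety with rays $\rho_{ij}=\mathbf e_i+\mathbf f_j$ for $(i,j)\in\Pi$, whose cones are the chains in $\Pi$. We allow $n=0$ or $k=0$ in this definition, and then $Y$ is affine space. Write $D_{ij}$ for the toric divisors. Two of them meet only if their indices are comparable, and
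$$\operatorname{div}X_i=\sum_jD_{ij},\qquad \operatorname{div}V_j=\sum_iD_{ij}.$$
We use abbreviations such as $D_{>a,j}=\sum_{i>a}D_{ij}$ and $X_{\le i}=X_1\cdots X_i$. Put
$$g_{ij}=V_{\le j}/X_{\le i},\qquad Z=Z_{n,k}=\{V_1=\dots=V_k=0\},\qquad D_\infty=\sum_{i\le n}D_{i,k+1}.$$

**Comparison with [LP2, §§1.3–1.4].** We number the $v_j$ in the opposite order, so their $C_{i,k-j}$ is our $g_{ij}$. Their chart $\phi$ corresponds to the maximal chain of $[1,n+1]\times[1,k]$ that passes from row $i$ to row $i+1$ in column $k+1-\phi(i)$. The coordinate dual to an element $(i,j)$ of this chain is:

- $V_j$, if it is alone in its column;
- $g_{i,j-1}^{-1}$, if it is the first of several in its column;
- $g_{i-1,j}$, if it is the last of several;
- $X_i$ otherwise.

These are their coordinates $S_\phi$. Hence $\mathcal Y_{n,k}=Y\setminus D_\infty$ and $\mathcal Z_{n,k}=Z\setminus D_\infty$. Their compactification is the divisor $D_{n+1,k+1}$ of $\mathcal Y_{n,k+1}$, whose fan is the one above. So $\overline{\mathcal Y}_{n,k}=Y$ and $\overline{\mathcal Z}_{n,k}=Z$.

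**$Y$ as an iterated blow-up.** Start with the fan of $\mathbb A^m$. Star-subdivide the cones $\langle \mathbf e_i,\mathbf f_j\rangle$, for $i\le n$ and $j\le k$, in lexicographic order. In the expansion of a vector, step $(i,j)$ replaces as much of $\mathbf e_i+\mathbf f_j$ as possible by $\rho_{ij}$. This is the north-west corner rule, which produces the unique nonnegative expansion supported on a chain. So the final variety is $Y$.

No centre lies in an earlier exceptional divisor. Hence the exceptional divisor $\mathsf D$ of step $(i,j)$ has total transform $D_{ij}$.

Just after that step, a cone containing $\rho_{ij}$ has two parts. The first is a chain ending at $(i,j)$. The second is a subset of $\{\mathbf e_a,\mathbf f_b:a\ge i,\ b\ge j\}$ that does not contain both $\mathbf e_i$ and $\mathbf f_j$. Therefore
$$\mathsf D=\mathsf C\times\mathbb P^1,\qquad \mathsf C=Y_{i-1,j-1}\times\mathbb A^{n-i}\times\mathbb A^{k-j}.$$
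Here $\mathsf C$ is the centre, and $g_{ij}$ is the coordinate on $\mathbb P^1$.

All line bundles below are written as fractional ideals, which fixes their equivariant structures. For $i\le n$ and $j\le k$ put
$$N_{ij}=\mathcal O_{D_{ij}}(-D_{>i,j})=V_{\le j}\cdot\mathcal O_{D_{ij}}\Big(\sum_{a\le i,\ b\le j}D_{ab}\Big).$$
The two expressions agree because $D_{ab}$ misses $D_{ij}$ when $a>i$ and $b<j$.

An $n$-element set $T\subset[1,m]$ determines sets $I=\{i_1<\dots<i_r\}$ and $J=\{j_1<\dots<j_r\}$ of equal size by
$$\{z_t:t\in T\}=\{X_i:i\notin I\}\cup\{U_j:j\in J\}.$$
Call the $(i_\nu,j_\nu)$ the *pairs* of $T$. Put $N_T=\bigotimes_\nu N_{i_\nu j_\nu}$, which is $\mathcal O_Y$ if $r=0$.

**Lemma 2.** *The sheaves $N_T$ generate $D^b(Y)$. For $T\neq T'$ we have $R\Gamma(N_T\otimes^L N_{T'})=0$, and*
$$R\Gamma(N_T\otimes^L N_T)=\Big(\prod_\nu g_{i_\nu j_\nu}\Big)\,\Bbbk[X_i,V_j:i\notin I,\ j\notin J]\,[-r].$$
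*The remaining $X_i$ and $V_j$ act by zero.*

*Proof.* We use induction on $n$. Let $(i,j)$ be the last pair of $T$. The second formula for $N_{ij}$ shows that $N_T$ is pulled back from step $(i,j)$. At that step it equals
$$\iota_*\big(N'\boxtimes\mathcal O(-[0])\big).$$
Here $\iota$ is the inclusion of $\mathsf D=\mathsf C\times\mathbb P^1$, and $N'$ is the sheaf of the same kind on $Y_{i-1,j-1}$ given by the earlier pairs, pulled back to $\mathsf C$. Orlov's theorem [Or] says that the derived category of the blow-up is generated by pullbacks and the objects $\iota_*(G\boxtimes\mathcal O(-1))$ with $G\in D^b(\mathsf C)$. Generation follows.

If neither $T$ nor $T'$ has any pairs, the cohomology is $\Bbbk[X,V]$. Otherwise take the lexicographically last pair $(i,j)$ occurring in either. By the projection formula we may compute at that step.

Suppose the pair occurs only in $T$. Then $L\iota^*N_{T'}$ is pulled back from $\mathsf C$. The cohomology vanishes because $\mathcal O_{\mathbb P^1}(-1)$ is acyclic.

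Suppose it occurs in both. Use the triangle $G(-\mathsf D)[1]\to L\iota^*\iota_*G\to G$. After tensoring with the other factor, the first term has degree $-1$ on $\mathbb P^1$ and is acyclic. What remains is
$$R\Gamma(\mathsf C,N'\otimes^LN'')\otimes R\Gamma\big(\mathbb P^1,\mathcal O(-2[0])\big).$$
The second factor is $\Bbbk\, g_{ij}[-1]$, and induction applies to the first. ∎

## 4. Koszul duality and interval sheaves

Let $J\subset[1,k]$. Choose divisors $0\le\Delta_j\le\operatorname{div}V_j$ for $j\in J$, and an equivariant line bundle $\mathcal L$. Let $K$ be the Koszul resolution on $Y$ of
$$N=\mathcal L\otimes\bigotimes_{j\in J}\mathcal O_{\Delta_j}.$$
Restricting the chain of inclusions
$$\cdots\to V_j\mathcal O(-\Delta_j)\to V_j\mathcal O\to\mathcal O(-\Delta_j)\to\mathcal O\tag{1}$$
to $Z$ gives a 2-periodic complex.

In each toric chart, different $V_j$ are products of disjoint sets of coordinates. By the Künneth formula, the tensor product of $\mathcal L$ with the complexes (1) is therefore a locally free resolution of the ordinary restriction $N|_Z$. This is the Tate–Shamash–Eisenbud resolution [Ei]. We let $U_j$ act as the periodicity operator of the $j$-th factor. It has degree $(2,V_j^{-1})$.

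Let $F$ be a bounded complex of coherent sheaves on $Z$, and let $\check C$ denote Čech cochains for the toric cover. Then $\operatorname{Ext}^*_Z(N|_Z,F)$ is computed by
$$\check C\big(\mathcal Hom_Y(K,F)\big)[U_j:j\in J],\qquad\text{with differential } d+\sum U_jh_j .\tag{2}$$
Here $h_j$ is the standard null-homotopy of $V_j$ on $K$.

**Lemma 3.**

1. *There is a convergent spectral sequence $\operatorname{Ext}^*_Y(N,F)[U_j:j\in J]\Rightarrow\operatorname{Ext}^*_Z(N|_Z,F)$. The abutment is finitely generated over $R$.*
2. *If $\operatorname{Ext}^*_Z(N|_Z,F)=0$, then $\operatorname{Ext}^*_Y(N,F)=0$.*

*Proof.* Filter (2) by powers of the $U_j$. The filtration is finite in each cohomological degree. The first page is finite over $R$, because $Y$ is proper over $\mathbb A^m$ and the $V_j$ kill $F$. This proves (1). Setting the $U_j$ to zero in (2) amounts to taking iterated cones, which proves (2). ∎

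Adding an index $j$ to $J$ with $\Delta_j=\operatorname{div}V_j$ does not change $N|_Z$. The new factor is homotopy equivalent to $\mathcal O_Z$, and the new $U_j$ acts by zero. So we may always take $J=[1,k]$.

Then $K[U]$ is a matrix factorization of $\sum U_jV_j$. The complexes $\check C(\mathcal Hom_Y(K,K'))[U]$ form an $R$-linear dg category, which acts on the periodic resolutions. They compute $\operatorname{Ext}_Z$, because their natural map to (2) is a quasi-isomorphism on each graded piece of the $U$-filtration. In particular $R$ acts centrally on morphisms between these sheaves.

**Interval sheaves.** The components of $Z$ are the intersections $\bigcap_jD_{c_j,j}$. They are indexed by sequences $1\le c_1\le\dots\le c_k\le n+1$. A *box* $\Omega$ is a set of such sequences defined by inequalities $l_j<c_j\le u_j$, where $0\le l_j\le u_j\le n+1$. Define
$$M(\Omega)=\bigotimes_{j=1}^k\mathcal O(-D_{>u_j,j})\big/\mathcal O(-D_{>l_j,j})=\mathcal O_W\Big(-\sum_jD_{>u_j,j}\Big).$$
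Here $W$ is the union of the components indexed by $\Omega$. These sheaves have the form just considered.

Cutting one interval gives an exact sequence
$$0\to M(\Omega\cap\{c_j\le a\})\to M(\Omega)\to M(\Omega\cap\{c_j>a\})\to0.\tag{3}$$
The sheaf of an empty box is zero. Two presentations of a nonempty box can be trimmed to their intersection by removing empty slices. So by (3), $M(\Omega)$ depends only on the set $\Omega$.

Put $\mathbb D=R\mathcal Hom_Z(-,\mathcal O_Z)$. Dualizing (1) gives
$$\mathbb DM(\Omega)=\mathcal O_W\Big(-\sum_jD_{\le l_j,j}\Big).\tag{4}$$

## 5. The mirror objects

A state $S$ determines $1\le\alpha_1<\dots<\alpha_r\le n$ and $0\le\beta_1<\dots<\beta_r\le k$ by
$$[0,n-1]\setminus S=\{n-\alpha_\nu\},\qquad S\cap[n,m]=\{n+\beta_\nu\}.$$
We use the conventions $\alpha_0=0$, $c_0=1$ and $c_{k+1}=n+1$. Define
$$P_S=M\big(\{c_{\beta_\nu}\le\alpha_\nu<c_{\beta_\nu+1}\ \text{for all }\nu\}\big)\Big[\sum\beta_\nu\Big].$$
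For $T$ with pairs $(i_\nu,j_\nu)$, define
$$\nabla_T=M\big(\{c_{j_\nu}=i_\nu\ \text{for all }\nu\}\big)\Big[\sum j_\nu\Big]=N_T|_Z\Big[\sum j_\nu\Big].$$
Finally put $\theta_S=\prod_\nu X_{\le\alpha_\nu}U_{\le\beta_\nu}$. Up to a factor independent of $S$, this monomial is $\prod_{s\in S}z_1\cdots z_s$. Hence
$$\theta_S/\theta_{T-1}=z^{S,T}\quad\text{for every vertex $T$ of }S.\tag{5}$$

The next three lemmas show that $P_S$ is built from the $\nabla_T$, that it is also built from their duals, and that these two families are orthogonal.

**Lemma 4.** *For any state $S$, the object $P_S$ is an iterated extension in $D^b_{\mathbb T}(Z)$ of the $\nabla_T$, where $T$ runs over the vertices of $S$. Each occurs once, without shift or twist.*

*Proof.* Consider the conditions
$$\mathsf a_\nu:\ c_{\beta_\nu}\le\alpha_\nu<c_{\beta_\nu+1},\qquad\qquad \mathsf b_\nu(j):\ \alpha_{\nu-1}<c_j\le\alpha_\nu .$$
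We replace the $\mathsf a_\nu$ one at a time, in the order $\nu=r,\dots,1$. When we treat $\nu$, the condition $\mathsf a_{\nu-1}$ is still imposed, and it forces $c_{\beta_\nu}>\alpha_{\nu-1}$. For $\nu=1$ this inequality is automatic.

Keep the other conditions, and cut the box $\mathsf b_\nu(\beta_\nu)$ according to whether $c_{\beta_\nu+1}\le\alpha_\nu$. The lower part is $\mathsf b_\nu(\beta_\nu+1)$, and the upper part is $\mathsf a_\nu$. By (3), $M(\mathsf a_\nu)[\beta_\nu]$ is an extension of the two objects $M(\mathsf b_\nu(j))[j]$ with $j\in\{\beta_\nu,\beta_\nu+1\}$.

At the end we have the boxes $\bigcap_\nu\mathsf b_\nu(j_\nu)$, shifted by $\sum j_\nu$. Such a box is empty unless the $j_\nu$ are distinct and at most $k$. The condition $\mathsf b_1(0)$ is vacuous. Cutting further by (3) gives one $\nabla_T$ for each choice of $i_\nu\in(\alpha_{\nu-1},\alpha_\nu]$. If $j_1=0$, the first pair is omitted.

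These choices are exactly the vertices of $S$. To see this, regard $s\in S$ as an edge from $s$ to $s+1$. A vertex chooses distinct endpoints in $[1,m]$ for these edges.

- The run of edges joining the indices of $X_{\alpha_{\nu-1}+1},\dots,X_{\alpha_\nu}$ omits exactly one of them, $X_{i_\nu}$.
- The run starting at $0$ must omit $0$.
- The edge $n+\beta_\nu$ chooses $n+j_\nu$, with $j_\nu\in\{\beta_\nu,\beta_\nu+1\}$.

If $j_1=0$, that edge takes the index of $X_1$. This forces $i_1=1$ and cancels the first pair. ∎

**Lemma 5.** *For a left state $S$, there is a homogeneous isomorphism $P_S\to\mathbb DP_S$ of degree $\deg\theta_S$.*

*Proof.* Here every $\beta_\nu<k$. By (4), the unshifted sheaf and its dual are
$$\mathcal O_W\Big(-\sum_\nu D_{>\alpha_\nu,\beta_\nu}\Big)\qquad\text{and}\qquad\mathcal O_W\Big(-\sum_\nu D_{\le\alpha_\nu,\beta_\nu+1}\Big),$$
with $D_{>\alpha,0}=0$. For $(\alpha,\beta)=(\alpha_\nu,\beta_\nu)$ we have
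$$\operatorname{div}g_{\alpha\beta}=\sum_{i>\alpha,\ j\le\beta}D_{ij}-\sum_{i\le\alpha,\ j>\beta}D_{ij}.$$
Because of $\mathsf a_\nu$, the terms with $j<\beta$ or $j>\beta+1$ miss $W$. So near $W$ this divisor equals $D_{>\alpha,\beta}-D_{\le\alpha,\beta+1}$.

Multiplication by $\prod g_{\alpha_\nu\beta_\nu}^{-1}$ is therefore an isomorphism between the two sheaves. It has the weight of $\theta_S$. After the shifts it has cohomological degree $2\sum\beta_\nu$, as required. ∎

**Lemma 6.** *For $T\ne T'$ we have $\operatorname{Ext}^*_Z(\mathbb D\nabla_T,\nabla_{T'})=0$. As graded $R$-modules,*
$$\operatorname{Ext}^*_Z(\mathbb D\nabla_T,\nabla_T)\cong\theta_{T-1}^{-1}\,\Bbbk[z_T].$$

*Proof.* By (4), $\mathbb D(N_T|_Z)=N^\dagger|_Z$, where $N^\dagger=\bigotimes_\nu\mathcal O_{D_{i_\nu j_\nu}}(-D_{<i_\nu,j_\nu})$. The Koszul resolution gives
$$R\mathcal Hom_Y(N^\dagger,\mathcal O_Y)=\Big(\prod_{j\in J}V_j^{-1}\Big)N_T[-r].$$
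The sheaf $N_{T'}|_Z$ is the tensor product of $N_{T'}$ with the Koszul complex on the $V_j$, $j\notin J'$, where $J'$ is the set attached to $T'$.

By Lemma 2, $\operatorname{Ext}^*_Y(N^\dagger,N_{T'}|_Z)$ vanishes for $T\neq T'$. For $T=T'$ it equals
$$\Big(\prod_\nu V_{<j_\nu}/X_{\le i_\nu}\Big)\,\Bbbk[X_i:i\notin I],$$
in cohomological degree $2r$.

The spectral sequence of Lemma 3 then lies in even degrees, with one filtration piece in each. So it degenerates, and its effect is to adjoin the $U_j$, $j\in J$, freely. This gives $\Bbbk[z_T]$.

After the shifts, the generator has cohomological degree $-2\sum(j_\nu-1)$. The state $T-1$ has $(\alpha_\nu,\beta_\nu)=(i_\nu,j_\nu-1)$, so the generator has the degree of $\theta_{T-1}^{-1}$. ∎

Dualize the filtration of Lemma 4, and apply Lemmas 5 and 6 and equation (5). For every left state $S$ we obtain
$$\operatorname{Ext}^*_Z(P_S,\nabla_T)\cong\begin{cases}z^{S,T}\,\Bbbk[z_T]&\text{if }S\in\mathcal S_T,\\0&\text{otherwise.}\end{cases}\tag{6}$$

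## 6. Proof of Theorem B

Let $P=\bigoplus P_S$, summed over the left states. Let $\mathcal E$ be its $R$-linear dg endomorphism algebra from §4, and put $E=H^*\mathcal E$.

**Proposition 7.** *There is an isomorphism $E\cong B$ of graded $R$-algebras. The dg algebra $\mathcal E$ is formal, compatibly with the grading and the action of $R$.*

*Proof.* **Step 1: graded dimensions.** Apply $\operatorname{Ext}^*(P_S,-)$ to the filtration of $P_{S'}$ from Lemma 4. All connecting maps vanish, because they are $R$-linear and $\operatorname{Hom}_R(\Bbbk[z_T],\Bbbk[z_{T'}])=0$ for $T\ne T'$.

By (6), $E(S,S')$ is therefore filtered by the modules $z^{S,T}\Bbbk[z_T]$, one for each common vertex. By Lemma 1 it has the same graded dimension as $B(S,S')$. This dimension is at most one in each degree.

Let $E_T$ be the localization of $E$ at the variables $z_t$, $t\in T$. The filtration shows that
$$E\to\prod_TE_T$$
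is injective. It also shows that $E_T(S,S')$ is free of rank one over $\Bbbk[z_T^{\pm1}]$ if $S,S'\in\mathcal S_T$, and is zero otherwise.

**Step 2: moves.** Let $S\to S'$ be a right move across $t$. We construct a map $\mathsf r:P_S\to P_{S'}$ of degree zero and a homogeneous map $\mathsf l$ in the other direction. Both composites will be $z_t$, up to sign.

*Suppose $z_t=X_a$.* The move changes a pair $(\alpha,\beta)=(a-1,\beta)$ into $(a,\beta)$. For $a=1$ it creates the pair $(1,0)$. So the bound $l_{\beta+1}$ increases from $a-1$ to $a$, and so does $u_\beta$ when $\beta\geq1$.

The inclusions of the defining ideals induce $\mathsf r$. The function $X_a$ vanishes on $D_{aj}$ for every $j$, so multiplication by $X_a$ induces a map $\mathsf l$ back. Both composites are $X_a$.

*Suppose $z_t=U_b$.* The move changes $(\alpha,b-1)$ into $(\alpha,b)$. Present both boxes with the inequalities $c_{b-1}\le\alpha<c_{b+1}$ included. The presentations then differ only in column $b$, where the intervals are $(\alpha,n+1]$ and $(0,\alpha]$.

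Put $\mathcal I=\mathcal O(-D_{>\alpha,b})$. The corresponding factors (1) are
$$[\cdots\to V_b\mathcal I\to V_b\mathcal O\to\mathcal I\to\mathcal O]\qquad\text{and}\qquad[\cdots\to V_b\mathcal I\to V_b\mathcal O\to\mathcal I].$$
Deleting the rightmost term of either complex gives a shift of the other, twisted by $V_b$ in the second case. These two projections define $\mathsf r$ and $\mathsf l$. Their composites are the periodicity operator $U_b$, up to sign.

In both cases, adjust the sign of $\mathsf l$ so that $\mathsf l\mathsf r=z_t$. A move within $\mathcal S_T$ crosses an element of $T$. So in $E_T$ the map $\mathsf r$ is invertible, and $\mathsf l=z_t\mathsf r^{-1}$.

**Step 3: normalization.** Consider a cube in the complex of left states, with least corner $S$. All its corners lie in $\mathcal S_{S+1}$, so all composites of right moves in it are nonzero.

By Step 1, the two composites around any square differ by an element of $\Bbbk^\times$. Comparing the six composites across a 3-cube shows that these scalars form a 2-cocycle. The complex is contractible, so we can rescale the maps $\mathsf r$ to make every square commute. Rescale the maps $\mathsf l$ inversely.

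**Step 4: identification.** The complex on $\mathcal S_T$ is connected and simply connected. So the maps $\mathsf r$ give an isomorphism
$$E_T\cong\operatorname{Mat}_{\mathcal S_T}(\Bbbk[z_T^{\pm1}]),$$
under which $\mathsf r$ has entry $1$ and $\mathsf l$ has entry $z_t$. These are the images of the moves in Lemma 1(2).

The moves and idempotents generate $B$ over $R$. So inside the product of matrix algebras, $E$ contains $B$. Step 1 gives equality.

Finally, $E$ lies in $\delta$-degree zero. Truncation with respect to $\delta$ gives graded $R$-linear quasi-isomorphisms $\mathcal E\leftarrow\tau_{\le0}\mathcal E\to B$. ∎

After regrading by $\delta$, the $H$-graded dg modules over $B$ are ordinary complexes of $H$-graded $B$-modules. By Lemma 3(1) we obtain a functor
$$\Phi=R\operatorname{Hom}_Z(P,-):D^b_{\mathbb T}(Z)\to D^b(\operatorname{gr}B).$$

**Lemma 8.** *Every finitely generated graded module over $B$ or $A$ is perfect.*

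*Proof.* Give each move length $1$ and each $z_t$ length $2$. Then $B$ is noetherian and nonnegatively graded, and the idempotents span its length-zero part. By the theory of minimal resolutions, it suffices to show that the one-dimensional simple modules $\Bbbk_S$ are perfect.

The largest vertex of a left state $S$ is $S+1$, and every $T$ arises in this way. By Lemma 4 and induction, $P$ generates every $\nabla_T$. Hence $\Phi(\nabla_T)$ is perfect.

By (6), $\Phi(\nabla_T)$ is a module on which the $z_t$, $t\in T$, form a regular sequence. Its quotient by them is therefore perfect. Up to twist, the composition factors of this quotient are the $\Bbbk_S$ with $S\in\mathcal S_T$, each occurring once. The least such $S$ is $T-1$. Downward induction shows that all the simple modules are perfect.

Let $B^+$ be the algebra $B$ for the parameters $(n,k+1)$, graded by the exponent of $z_{m+1}$. Then $A$ is its degree-zero part. Regard an $A$-module as a $B^+$-module in degree zero. The degree-zero part of its finite minimal resolution is a finite projective resolution over $A$. ∎

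**Proposition 9.** *The functor $\Phi$ is an equivalence, and $P$ generates $D^b(Z)$.*

*Proof.* The functor $\Phi$ identifies the subcategory generated by $P$ with the perfect complexes. It is also bijective on morphisms out of that subcategory. By Lemma 8, every $F$ therefore fits into a triangle $F'\to F\to F''$, with $F'$ generated by $P$ and $\Phi F''=0$.

Since $P$ generates the $\nabla_T$, we have $\operatorname{Ext}_Z^*(N_T|_Z,F'')=0$ for all $T$. Lemma 3(2) gives $\operatorname{Ext}^*_Y(N_T,F'')=0$. Lemma 2 then gives $F''=0$.

Every coherent sheaf on $Z$ is filtered by sheaves on irreducible components. These components are smooth quasi-projective toric varieties, so their derived categories are generated by line bundles, which admit equivariant structures. Thus equivariant objects generate $D^b(Z)$, and so does $P$. ∎

Put $\mathcal K=\{M\in D^b(\operatorname{gr}B):Me=0\}$.

**Proposition 10.** *For $F\in D^b_{\mathbb T}(Z)$, we have $\Phi F\in\mathcal K$ if and only if $F$ is supported on $D_\infty$.*

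*Proof.* The divisor $D_{n+1,k}$ is isomorphic to $Y_{n,k-1}$ and misses $D_\infty$. Put $Z_0=Z\cap D_{n+1,k}\cong Z_{n,k-1}$.

A bounded state $S$ has $\alpha_r=n$ and $\beta_r<k$, so $c_k=n+1$ throughout its box. Thus $P_S$ is the pushforward of the object $P_S$ defined on $Z_{n,k-1}$ by the same set $S$. In particular, $F$ supported on $D_\infty$ has $\Phi F\in\mathcal K$.

Conversely, work on $Z_{n,k-1}$. The least vertex of a state $S\subset[1,m-1]$ is $S$ itself, and every $T$ arises in this way. By Lemma 4 and downward induction, these $P_S$ generate all the $\nabla_T$. By Lemma 4 and Proposition 9, they generate $D^b(Z_0)$. When $k=1$ this is immediate, since $Z_0=\mathbb A^n$ and the object is its structure sheaf.

So if $\Phi F\in\mathcal K$, then $\operatorname{Ext}^*_Z(\mathcal O_p,F)=0$ for every closed point $p\in Z_0$. The support of $F$ therefore misses $Z_0$.

The support is closed and $\mathbb T$-invariant. If it met $Y\setminus D_\infty$, it would contain the origin of a toric chart of $Y\setminus D_\infty$. Every such origin lies in $Z_0$, since every maximal chain of $[1,n+1]\times[1,k]$ contains $(n+1,k)$. Hence $F$ is supported on $D_\infty$. ∎

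The quotient of $D^b_{\mathbb T}(Z)$ by the complexes supported on $D_\infty$ is $D^b_{\mathbb T}(Z\setminus D_\infty)$. The quotient of $D^b(\operatorname{gr}B)$ by $\mathcal K$ is $D^b(\operatorname{gr}eBe)$. Together with Propositions 7, 9 and 10, this proves Theorem B. ∎

## 7. Proof of Theorem A

Number the boundary circles of $\Sigma$ by $0,\dots,m$, in the order $x_{n+1},x_n,\dots,x_1,v_1,\dots,v_k$. Choose disjoint arcs $L_0,\dots,L_m$, with $L_i$ joining circle $i$ to circle $i+1$ modulo $m+1$. They cut $\Sigma$ into two discs.

Put two stops $q,q'$ on circle $0$, so that the boundary flow meets $L_0,q,L_m,q'$ in this cyclic order. The stop $\Lambda$ is the one defined by $q$. Let $\lambda$ and $\lambda'$ be small arcs cutting off $q$ and $q'$. Put $L_S=\prod_{s\in S}L_s$.

We use the Fukaya categories and conventions of [LP1, LP2], in which the conjectures are formulated. Our symplectic input consists of the following known results.

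- **(F1)** [Au, Thm. 1; LP1, §2] Suppose disjoint arcs cut $\Sigma$ into discs with at most one stop each. Then the products of $n$ of these arcs generate the partially wrapped category. Morphism complexes between products of disjoint arcs are spanned by matchings of the factors by identities or by Reeb chords avoiding the stops.
- **(F2)** [LP1, Thm. 3.2.5 and Rem. 3.2.7] With the stops $q,q'$, we have $\bigoplus\operatorname{Hom}^*(L_S,L_{S'})\cong A$. The generators $\gamma_{SS'}$ are homogeneous, and $z_i$ is the class that winds once around circle $i$.
- **(F3)** [LP1, §3; LP2, §3; see also GPS] Removing $q$ is the quotient by the subcategory generated by the $\lambda\times L_{S'}$ with $|S'|=n-1$. The same holds for $q'$ and $\lambda'$.

Products of arcs are contractible. Choosing their lifts to the $H$-cover of $\mathcal V$ grades the Floer complexes by $H$, and all operations preserve this grading. The category $\mathcal W^H$ consists of summands of homogeneous twisted complexes, with morphisms of weight zero. The group $\mathbb Z\times H$ is the grading group $\mathbb L$ of [LP2].

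Generation statements pass to $\mathcal W^H$. Indeed, $G$ generates $L$ exactly when $\operatorname{id}_L$ comes from $\hom(G,L)\otimes^L_{\hom(G,G)}\hom(L,G)$, and we may take the weight-zero part of a preimage.

**Two stops.** For $\eta_0$, the classes $z_i$ have the degrees assigned in §2. Note here that [LP2] orients the circles $v_j$ opposite to the boundary orientation.

The degrees of the right moves form a 1-cocycle on the contractible complex of states. Changing the gradings and lifts of the $L_S$ makes them all zero. Then $A$ has the grading of §2, and so lies in $\delta$-degree zero.

On a graded minimal model, $\mu^d$ has $\delta$-degree $2-d$. It therefore vanishes for $d\neq2$. So the two-stop category is $\operatorname{Perf}A$. By Lemma 8, its graded version is $D^b(\operatorname{gr}A)$.

**The stop subcategories.** Let $\mathcal D$ and $\mathcal D'$ be the subcategories in (F3) for $q$ and $q'$.

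No chord runs from $L_i$ to $\lambda$ when $i\ne0$. So $\operatorname{Hom}^*(L_S,\mathcal D)=0$ whenever $0\notin S$. Morphisms out of these $L_S$ are therefore unchanged in the quotient by $\mathcal D$. By (F1) for the arcs $\lambda,L_1,\dots,L_m$, these $L_S$ generate that quotient. An object right orthogonal to them thus vanishes in the quotient, and so lies in $\mathcal D$. The same argument applies to $q'$. Hence
$$\mathcal D=\{M:Me_r=0\},\qquad\mathcal D'=\{M:Me_l=0\}.$$

**One stop.** The same argument shows that the quotient by $\mathcal D'$ is generated by the $L_S$ for left states $S$, with unchanged morphisms. So
$$\mathcal W(\mathcal V,\Lambda,\eta_0)\simeq\operatorname{Perf}B,\qquad \mathcal W^H(\mathcal V,\Lambda)\simeq D^b(\operatorname{gr}B),$$
and the quotient functor is $M\mapsto Me_l$. Propositions 7 and 9 now give the two partially wrapped equivalences. They are compatible with forgetting the $H$-grading.

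**No stops.** We claim that the image of the graded category $\mathcal D$ generates $\mathcal K$. The image is clearly contained in $\mathcal K$.

For the converse we first show that
$$e_lAe_r=e_lAeAe_r.\tag{7}$$
Let $S,S'$ be close, with $0\notin S$ and $m\notin S'$. Put $s_0=0$ and $s'_{n+1}=m$. There is an $a\in[0,n]$ with $s_a<s'_{a+1}$. Otherwise closeness would give $s_a\le a$ for all $a$, and then $m\le s_n\le n$, which is false. The state $\{s_1,\dots,s_a,s'_{a+1},\dots,s'_n\}$ is bounded, and $\gamma_{SS'}$ factors through it. This proves (7).

Now let $M\in\operatorname{gr}B$ satisfy $Me=0$. Form the ordinary tensor product $\widetilde M=M\otimes_Be_lA$. Then $\widetilde Me_l=M$, and $\widetilde Me_r=0$ by (7). So $M$ lies in the image of $\mathcal D$. Such modules generate $\mathcal K$, which proves the claim.

By (F3) and Proposition 10,
$$\mathcal W^H(\mathcal V)\simeq D^b(\operatorname{gr}B)/\mathcal K\simeq D^b_{\mathbb T}(Z\setminus D_\infty).$$

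Finally, forget the $H$-grading. The stop subcategory is generated by the gradable objects $\lambda\times L_{S'}$. The category of complexes supported on $Z\cap D_\infty$ is generated by equivariant ones, by the last paragraph of the proof of Proposition 9. So these two subcategories correspond under $\mathcal W(\mathcal V,\Lambda,\eta_0)\simeq D^b(Z)$. Taking quotients gives
$$\mathcal W(\mathcal V,\eta_0)\simeq D^b(\mathcal Z_{n,k}).\qquad∎$$

## 8. The deformation and the total space

The main theorem of [OS2] characterizes an $A_\infty$-deformation by its weights. There is an analogous statement here.

Let $\epsilon_1,\dots,\epsilon_k$ be parameters with $\deg\epsilon_j=\deg V_j$. A *graded deformation* of $B$ is a curved $A_\infty$-structure on $B[\epsilon]$ that preserves weights, is multilinear over $\Bbbk[\epsilon]$ and the idempotents, and reduces to $B$ at $\epsilon=0$.

**Theorem C.**

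1. *Every graded deformation is $B[\epsilon]$ with its ordinary product and curvature $\sum\kappa_j\epsilon_jU_j$, for some $\kappa_j\in\Bbbk$. Up to rescaling the $\epsilon_j$, exactly one is nontrivial in every coordinate direction.*
2. *Let $\mathbf B=B\otimes\bigwedge(\xi_1,\dots,\xi_k)$ with $d\xi_j=U_j$. Then $\operatorname{Perf}\mathbf B$ is equivalent to the subcategory of $D^b(\overline{\mathcal Y}_{n,k})$ supported on $\overline{\mathcal Z}_{n,k}$.*

The algebra $\mathbf B$ is the Koszul dual, in the variables $\epsilon_j$, of the deformation in (1). It is an idempotent truncation of one of the oriented bordered algebras of [OS1].

*Proof.* (1) We have $\delta(\epsilon_j)=2$. So the coefficient of a monomial $\epsilon^a$ in $\mu^d$ vanishes unless $2-d=2|a|$. The only possible new term is $\mu^0=\sum\epsilon_jw_j$, with $\deg w_j=\deg U_j$. The $A_\infty$-relations make $w_j$ central.

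In each factor of Lemma 1(2) with $n+j\in T$, the element $w_j$ is then a scalar matrix $\kappa_TU_j$. Two vertices of one left state have the same scalar.

Any two sets $T$ containing $n+j$ are connected by steps that move one element to an adjacent free position in $[1,m]\setminus\{n+j\}$. If $T<T'$ differ by such a step, both are vertices of $T'-1$. So $\kappa_T$ is constant, and $w_j=\kappa_jU_j$.

(2) By §4, $R\operatorname{End}_Y(P)=\mathcal E/(U_1,\dots,U_k)$. The $U_j$ form a regular sequence on the underlying graded module of $\mathcal E$. So this quotient is quasi-isomorphic to $\mathcal E\otimes\bigwedge(\xi)$. By the $R$-linear formality in Proposition 7, it is quasi-isomorphic to $\mathbf B$.

Every coherent sheaf supported on $Z$ is filtered by $\mathcal O_Z$-modules. So by Proposition 9, $P$ generates the stated subcategory. ∎

## References

- **[AAEKO]** M. Abouzaid, D. Auroux, A. Efimov, L. Katzarkov, D. Orlov, *Homological mirror symmetry for punctured spheres*, J. Amer. Math. Soc. 26 (2013).
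- **[Au]** D. Auroux, *Fukaya categories and bordered Heegaard-Floer homology*, Proc. ICM 2010, vol. II.
- **[Ei]** D. Eisenbud, *Homological algebra on a complete intersection, with an application to group representations*, Trans. Amer. Math. Soc. 260 (1980).
- **[GPS]** S. Ganatra, J. Pardon, V. Shende, *Sectorial descent for wrapped Fukaya categories*, J. Amer. Math. Soc. 37 (2024).
- **[GS]** B. Gammage, V. Shende, *Mirror symmetry for very affine hypersurfaces*, Acta Math. 229 (2022).
- **[Is]** M. U. Isik, *Equivalence of the derived category of a variety with a singularity category*, Int. Math. Res. Not. (2013).
- **[Ko]** D. Koževnikov, *Lagrangian skeleta of very affine complete intersections*, arXiv:2510.23418.
- **[LLLM]** S. Lee, Y. Li, S.-Y. Liu, C. Y. Mak, *Fukaya categories of hyperplane arrangements*, arXiv:2405.05856.
- **[LLM]** A. Lauda, A. Licata, A. Manion, *Strands algebras and the affine highest weight property for equivariant hypertoric categories*, arXiv:2107.06480.
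- **[LP1]** Y. Lekili, A. Polishchuk, *Homological mirror symmetry for higher-dimensional pairs of pants*, Compos. Math. 156 (2020), arXiv:1811.04264.
- **[LP2]** Y. Lekili, A. Polishchuk, *Homological mirror symmetry for the symmetric squares of punctured spheres*, Adv. Math. 418 (2023), arXiv:2105.03936.
- **[MSZ]** H. Morimura, N. Sibilla, P. Zhou, *Homological mirror symmetry for complete intersections in algebraic tori*, arXiv:2303.06955.
- **[Or]** D. Orlov, *Projective bundles, monoidal transformations, and derived categories of coherent sheaves*, Izv. Ross. Akad. Nauk Ser. Mat. 56 (1992).
- **[OS1]** P. Ozsváth, Z. Szabó, *Kauffman states, bordered algebras, and a bigraded knot invariant*, Adv. Math. 328 (2018).
- **[OS2]** P. Ozsváth, Z. Szabó, *The pong algebra*, arXiv preprint, December 2022.
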